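# High-dimensional CLT: The Optimal Rate for Arbitrary Covariance Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S_n$ be the scaled average of $n$ independent centered random vectors in $\mathbb R^p$ whose standardized coordinates are bounded by $B$. We prove that the Kolmogorov distance between the largest coordinate of $S_n-a$ and its Gaussian counterpart is at most a universal constant times the concentration function of the latter at scale $B\log(ep)/\sqrt n$. Nothing is assumed about the correlations. Consequently, the error over hyperrectangles is at most $CgB\log(ep)/\sqrt n$, where $g\lesssim\sqrt{\log(ep)}$ is the Gaussian width. This proves a conjecture of Chernozhukov, Chetverikov, Kato and Koike (2026) and matches their lower bounds. We also obtain the optimal rate under polynomial moments, a Cramér-type large deviation and a comparison of expected maxima.

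## 1 Introduction

Simultaneous inference about many means depends on the law of the largest coordinate of an average, often with far more coordinates than observations. Let $X_1,\dots,X_n\in\mathbb R^p$ be independent with mean zero, let $S_n=n^{-1/2}\sum_iX_i$, and let $Z$ be centered Gaussian with the same covariance matrix $\Sigma$. We study
$$\rho(S_n):=\sup_A|\mathbb P(S_n\in A)-\mathbb P(Z\in A)|,$$
where $A$ ranges over hyperrectangles. After rescaling the coordinates we may take $\Sigma_{jj}=1$. With $\|\cdot\|$ the $l_\infty$ norm, put
$$L:=\log(ep),\qquad g:=\mathbb E\|Z\|,\qquad \nu_q:=\Big(\frac1n\sum_i\mathbb E\|X_i\|^q\Big)^{1/q},$$
and let $\nu_\infty=B$ be the almost sure bound on the $\|X_i\|$.

Chernozhukov, Chetverikov and Kato (2017) obtained the rate $(\log^7(pn)/n)^{1/6}$ for light tails. Kuchibhotla, Mukherjee and Banerjee (2018, Theorem 3.2) brought in the anti-concentration constant $\Phi_{AC,0}$ of $\|Z\|$. For $l_\infty$ balls, i.i.d. observations and $q\ge3$, their bound is of order
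$$2^{-n}+\Phi_{AC,0}\Big(\frac{\lambda_n^2L^4}{n}\Big)^{1/6}+\Phi_{AC,0}\,\frac{\bar\nu_qL^{1-1/q}}{n^{1/2-1/q}},\tag{1.1}$$
where $\lambda_n$ is a third pseudo-moment and $\bar\nu_q$ is the pseudo-moment analogue of $\nu_q$. Chernozhukov, Chetverikov, Kato and Koike (2022) then reached $n^{-1/4}$ up to logarithms.

Faster rates were first proved under non-degeneracy of $\Sigma$; see Fang and Koike (2021), Kuchibhotla and Rinaldo (2020), Lopes (2022), Chernozhukov, Chetverikov and Koike (2023) and Fang, Koike, Liu and Zhao (2023). Under an eigenvalue condition, Aronow and Lopatto (2026) obtained the exact order $BL^{3/2}/\sqrt n$.

For unrestricted $\Sigma$, Gao and Zhang (2026) reached $n^{-1/3}$ and Lopes and Masini (2026) reached $n^{-1/2}$, both up to logarithms. The best bound to date is due to Chernozhukov, Chetverikov, Kato and Koike (2026), cited below as CCKK:
$$\rho(S_n)\le C\,\frac{gBL}{\sqrt n}\sqrt{D_n},\qquad D_n:=1+\log_+\frac{\sqrt n}{B\sqrt L}.\tag{1.2}$$
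They show that $D_n$ can be replaced by $\min\{D_n,L\}$, and removed under a gap condition on the pairwise correlations. They give lower bounds of order $gBL/\sqrt n$ and conjecture that this is the true rate for every $\Sigma$.

### 1.1 Our contributions

1. We prove the conjecture: $\rho(S_n)\le CgBL/\sqrt n$ for every covariance matrix and all $n$ and $p$.
2. We prove a stronger statement, in which the width is replaced by the actual concentration function of the Gaussian maximum (Theorem 3.1). This can gain a further factor $\sqrt L$.
3. For every $q\in(2,\infty]$ we prove $\rho(S_n)\le Cg\nu_qL^{1-1/q}n^{-1/2+1/q}$, with $C$ independent of $q$. Thus, with ordinary moments in place of pseudo-moments, only the last term of (1.1) is needed.
4. We remove the corresponding extra logarithm from the known bounds for sub-exponential coordinates and for Cramér-type large deviations. We also compare expected maxima with no condition on $\Sigma$ at all.

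### 1.2 Organization of the paper

Section 2 contains notation and two lemmas. Sections 3 and 4 state the results. Section 5 outlines the argument and says which parts come from earlier work. Section 6 concludes. Complete proofs are in the supplementary material.

## 2 Preliminaries

### 2.1 Notation and Setting

The letters $c,C$ denote positive universal constants. Let $Y_i$ be independent centered Gaussian vectors, independent of the data, with $\operatorname{Cov}(Y_i)=\operatorname{Cov}(X_i)$. Set
$$U_{n,k}:=n^{-1/2}(X_1+\dots+X_k+Y_{k+1}+\dots+Y_n),$$
so that $U_{n,n}=S_n$ and $U_{n,0}$ has the law of $Z$. Unless stated otherwise, $\Sigma_{jj}=1$ for all $j$. We write $\partial_y$ for the derivative in direction $y$. When $\Sigma$ is nonsingular, $|y|_\Sigma^2:=y^\top\Sigma^{-1}y$.

For real random variables, $d(U,U')$ is the Kolmogorov distance and $\mathcal Q(U;t):=\sup_s\mathbb P(s\le U\le s+t)$ is the concentration function. For $a\in\mathbb R^p$ define
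$$M_a(x):=\max_j(x_j-a_j),\qquad \mathcal Q_a(t):=\mathcal Q(M_a(Z);t).$$

### 2.2 Anti-concentration Inequalities

We use without comment that $\mathcal Q(U;\lambda t)\le(1+\lambda)\mathcal Q(U;t)$ and $\mathcal Q(U;t)\le\mathcal Q(U';t)+2d(U,U')$.

**Lemma 2.1.** *Let $t>0$.*

1. *If $|U-U'|\le R$, where $R$ is independent of $U$ and $\mathbb ER\le t$, then $d(U,U')\le2\mathcal Q(U;t)$ and $\mathcal Q(U;t)\le12\mathcal Q(U';t)$.*
2. *For every $a$, $\ c\min\{t,1\}\le\mathcal Q_a(t)\le gt$.*

Upper bounds of the kind in part 2 are known; see Chernozhukov, Chetverikov and Kato (2015) and CCKK.

### 2.3 Smooth Approximation of the Maximum

Fix $a\in\mathbb R^p$, $\beta>0$ and $h\ge2/\beta$. For $\tau\ge0$ define
$$F(x):=\frac1\beta\log\sum_je^{\beta(x_j-a_j)},\qquad\Omega(t):=\frac1{1+e^{-t/h}},\qquad u_\tau(x):=\mathbb E\,\Omega(F(x+\sqrt\tau Z)).$$
Suppressing $\tau$, put $\psi_j:=\partial_ju_\tau>0$, $\Psi:=\sum_j\psi_j$ and $\ell_j:=-\log\psi_j$. Define two quadratic forms in $y$,
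$$\mathcal I_x(y):=\sum_j\psi_j(x)\,(\partial_y\ell_j(x))^2,\qquad\mathcal K_x(y):=\sum_j\psi_j(x)\,\partial_y^2\ell_j(x).$$
We call them the *information* and the *curvature*. Differentiating $\psi_j=e^{-\ell_j}$ twice gives
$$\partial_y^2\Psi=\mathcal I(y)-\mathcal K(y).\tag{2.1}$$

**Lemma 2.2.**

1. *There are independent random variables $T,G_1,\dots,G_p$, with the $G_j$ standard Gumbel, such that $N:=(T+G_j/\beta)_{j\le p}$ satisfies $\mathbb E\|N\|\le C(h+L/\beta)$ and $u_\tau(x)=\mathbb P(M_a(x+\sqrt\tau Z+N)>0)$.*
2. *$|\partial_z\ell_j|\le3\beta\|z\|$ and $|\partial_z\log\Psi|\le\|z\|/h$.*
3. *Each $\ell_j$ is convex, and*
$$\mathcal I(y)\le\beta^2\sum_j\psi_jy_j^2,\qquad\mathcal K(y)\le2\beta^2\sum_j\psi_jy_j^2,\qquad|\partial_z\partial_y^2u_\tau|\le\|z\|\{\mathcal I(y)+\mathcal K(y)\}.$$
4. *If $\|z\|\le1/\beta$, then*
$$\mathcal K_{x+z}(y)\le C\mathcal K_x(y),\qquad\mathcal I_{x+z}(y)\le C\mathcal I_x(y)+C\beta^2\|z\|^2\mathcal K_x(y).$$
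5. *If $\Sigma$ is nonsingular and $\tau>0$, then $\psi_j\le\tau^{-1/2}$ and $\psi_j(\partial_y\ell_j)^2\le4\tau^{-5/4}\psi_j^{1/2}|y|_\Sigma^2$.*

*Parts 2–4 also hold with $\Omega(t)=t$, for an arbitrary covariance matrix.*

## 3 Main Results

### 3.1 Uniform CLT

**Theorem 3.1.** *Let $X_1,\dots,X_n$ be independent with mean zero and $\Sigma_{jj}=1$ for all $j$. For any $B>0$ put*
$$\varepsilon_n:=\frac{BL}{\sqrt n}+\frac1{B\sqrt n}\sum_{i=1}^n\mathbb E\big[\|X_i\|^2\mathbb 1\{\|X_i\|>B\}\big].$$
*Then for every $a\in\mathbb R^p$ and $1\le k\le n$,*
$$\sup_{s\in\mathbb R}\big|\mathbb P(M_a(U_{n,k})\le s)-\mathbb P(M_a(Z)\le s)\big|\le C\,\mathcal Q_a(\varepsilon_n).$$

**Corollary 3.1.** *For every $q\in(2,\infty]$,*
$$\max_{1\le k\le n}\rho(U_{n,k})\le C\,g\,\frac{\nu_qL^{1-1/q}}{n^{1/2-1/q}}.$$
*In particular, if $\|X_i\|\le B$ almost surely, then $\rho(S_n)\le CgBL/\sqrt n\le CBL^{3/2}/\sqrt n$.*

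*Proof.* For finite $q$, the choice $B=\nu_q(n/L)^{1/q}$ gives $\varepsilon_n\le2\nu_qL^{1-1/q}n^{-1/2+1/q}$. For $q=\infty$ take $B=\nu_\infty$. Apply Theorem 3.1 and Lemma 2.1(2) to the vectors $(X_i,-X_i)\in\mathbb R^{2p}$. This covers compact hyperrectangles, and the others are monotone limits. ∎

**Remark 3.1 (Optimality).** CCKK construct bounded examples with error of order at least $gBL/\sqrt n$, for widths ranging from a constant to order $\sqrt L$. For fixed $q>2$, their upper bound under a $q$-th moment of $\|X_i\|$ exceeds ours by the factor $\{\log(en)\}^{1/2-1/q}$, and their lower bound falls short of their upper bound by exactly that factor. Corollary 3.1 is therefore optimal up to constants along the dimension sequences they consider.

**Remark 3.2 (Comparison with (1.1)).** Suppose the coordinates have standard deviations in $[\sigma_{\min},\sigma_{\max}]$, and let $\mu$ be the median of $\|Z\|$. Since $\mathbb E\|Z\|\le\mu+\sigma_{\max}$, standardizing gives
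$$\max_k\rho(U_{n,k})\le C\,\frac{\mu+\sigma_{\max}}{\sigma_{\min}^2}\cdot\frac{\nu_qL^{1-1/q}}{n^{1/2-1/q}}.$$
The first fraction is at most a constant times the explicit $\Phi_{AC,0}$ of Kuchibhotla, Mukherjee and Banerjee (2018, Theorem 2.2). When the first fraction and $B$ are bounded, their requirement $L^4=o(n)$ becomes $L^2=o(n)$.

**Remark 3.3 (Beyond the width).** Suppose all correlations equal $1/2$. Then $g\asymp\sqrt L$, but $M_a(Z)$ has an independent $N(0,1/2)$ summand, so $\mathcal Q_a(t)\le t$ for every $a$. Theorem 3.1 gives the error $CBL/\sqrt n$ over all lower orthants. This is smaller by a factor $\sqrt L$ than the conjectured bound.

### 3.2 Sub-exponential Coordinates and Expected Maxima

The next bound is that of CCKK for sub-exponential coordinates, without their square-root logarithmic factor.

**Corollary 3.2.** *If $\mathbb E\exp(|X_{ij}|/K)\le2$ for all $i,j$, then $\rho(S_n)\le CgKL\log(en)/\sqrt n$.*

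The central step of the proof also gives a result in which the variances may be arbitrary.

**Theorem 3.2.** *Let $X_1,\dots,X_n$ be independent with mean zero and $\|X_i\|\le B$. For every $\Sigma$ and every $a$,*
$$|\mathbb EM_a(S_n)-\mathbb EM_a(Z)|\le\frac{CB\log p}{\sqrt n}.$$

For example, the Rademacher and Gaussian averages of a finite set $\mathcal T\subset\mathbb R^n$ differ by at most $C\log|\mathcal T|\max_{t\in\mathcal T}\|t\|$.

## 4 Cramér-type Large Deviation

Chernozhukov and Chetverikov (2026) turn absolute errors into relative errors by replicating the data. With Corollary 3.1 as input, their device gives the following. For arbitrary $\Sigma$, their Theorem 2.2 has an additional factor $\sqrt{\log(en)}$.

**Corollary 4.1.** *Suppose $\|X_i\|\le B$, and let $A$ be a hyperrectangle with $\alpha:=\mathbb P(Z\notin A)>0$. Put*
$$\gamma_n:=Bn^{-1/2}\big(g+\sqrt{\log(1/\alpha)}\big)\big(L+\log(1/\alpha)\big).$$
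*If $\gamma_n\le c$, then $|\mathbb P(S_n\notin A)/\alpha-1|\le C\gamma_n$.*

For the $l_\infty$ ball of radius $r$ we have $\gamma_n\le CB(g+r)(L+r^2)/\sqrt n$. When $B$ is fixed and $L=o(n^{1/3})$, this covers the classical range $r=o(n^{1/6})$.

## 5 Outline of the Proofs

Write $\delta=B/\sqrt n$, and let $\Lambda$ bound the densities of the smoothed maxima that occur below.

**Step A: Interpolation.** We follow $\mathbb Eu_\tau(W)$ along the Slepian path, on which $W$ is approximately $\sqrt{1-\tau}\,S_n$. The derivative in $\tau$ is bounded by $\delta$ times the expected information plus curvature. This sum is the analogue for our smoothing of the *facet sensitivity* of Lopes and Masini (2026), who also use log-concavity of the $\psi_j$ and a variational formula for the curvature. Bounds of order $1/\tau$ on such terms are the source of the extra logarithms in earlier work.

**Step B: Absorbing the information.** This is the main new step. We evaluate $u_\tau$ at a shifted point $b$, defined by
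$$x_j=b_j\pm\eta\log(1+\psi_j(b)/\kappa),$$
where $\eta$ is a large multiple of $\delta$. This amounts to an infimal or supremal convolution with an exponential penalty. The shift is at most $C\delta L$, and we pay for it only at the two ends of the path. In return, the derivative gains $\pm\eta$ times the information, much as in de Bruijn's identity. That term has a sign and dominates the information in the error. Each choice of sign yields one of the two inequalities.

**Step C: Controlling the curvature.** By (2.1) and Stein's identity, the expected curvature is bounded by the expected information plus a term with one derivative fewer. That term is of order $L\Lambda/\sqrt\tau$, which is integrable. To bound it we compare ridge measures with the probability of a thin layer, using the normal cones of Nazarov (2003). Facet and ridge estimates of this kind appear in Fang, Koike, Liu and Zhao (2023), Gao and Zhang (2026) and CCKK.

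**Step D: Very small times.** The shift in Step B is of order $\delta L$ only when $\tau\ge(ep)^{-12}$. For smaller $\tau$ we can afford powers of $p$. There we treat each facet separately, using two-dimensional concentration and a second application of Stein's identity.

**Step E: Recursion and truncation.** We bound $\Lambda$ by the Gaussian concentration function plus the error being estimated, and solve the resulting inequality. Unbounded vectors are handled by conditional truncation, a route also taken by CCKK.

## 6 Summary and Future Directions

For standardized sums, the Gaussian approximation error for a maximum is at most a constant times the Gaussian probability of the worst window of length $B\log(ep)/\sqrt n$. This determines the worst-case rate over hyperrectangles for bounded vectors and under a polynomial moment of the envelope.

Theorem 3.2 suggests that Theorem 3.1 may hold with no condition on the variances. We have not proved this, and for unequal variances our bounds pass through standardization. We also do not treat pseudo-moments or the bootstrap.

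---

# Supplementary Material

## S.1 Proofs of Lemmas 2.1 and 2.2

### Proof of Lemma 2.1

*Part 1.* The probability $\mathbb P(U'\le s)$ lies between $\mathbb P(U\le s-R)$ and $\mathbb P(U\le s+R)$. By independence,
$$d(U,U')\le\mathbb E\mathcal Q(U;R)\le(1+\mathbb ER/t)\,\mathcal Q(U;t)\le 2\mathcal Q(U;t).$$
Also $\mathbb P(R\le2t)\ge1/2$, so $\mathcal Q(U;t)\le2\mathcal Q(U';5t)\le12\mathcal Q(U';t)$.

*Part 2.* The Gaussian Poincaré inequality gives $\operatorname{Var}M_a(Z)\le1$. Hence $\mathcal Q_a(4)\ge3/4$, and the lower bound follows.

For the upper bound let $f=\beta^{-1}\log(1+e^{\beta(F-s)})$, $w=\nabla f$ and $w_0=1-\sum_jw_j>0$. By Cauchy–Schwarz,
$$\nabla^2f=\beta(\operatorname{diag}w-ww^\top)\succeq\beta w_0\operatorname{diag}w.$$
Gaussian integration by parts gives $g\ge\mathbb E[Z^\top\nabla f(Z)]\ge\beta\,\mathbb E[w_0(1-w_0)]$. The right side is the density at $s$ of $F(Z)$ plus an independent logistic variable of scale $1/\beta$. Let $\beta\to\infty$. ∎

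### Proof of Lemma 2.2

*Part 1.* Let $\alpha=1/(\beta h)$, and let $\mathsf S>0$ be a stable variable with $\mathbb Ee^{-\lambda\mathsf S}=e^{-\lambda^\alpha}$. If $G$ is an independent standard Gumbel variable, then
$$\mathbb P\{(G+\log\mathsf S)/\beta\le t\}=\exp(-e^{-t/h}).$$
Put $T=\beta^{-1}\log\mathsf S-hG'$, with $G'$ a further independent Gumbel variable. Then $T+G/\beta$ is $h$ times a difference of independent Gumbel variables, so it has distribution function $\Omega$. In particular $\mathbb E|T|\le Ch$. Since $\max_j(x_j-a_j+G_j/\beta)$ has the law of $F(x)+G/\beta$, part 1 follows.

*The case $\tau=0$.* Mark this case by a superscript $0$. Put $\pi=\nabla F$, which is a probability vector, and let $\omega=\Omega'$ and $\chi(t)=\beta t-\log\omega(t)$. Then
$$\psi_j^0=\omega(F)\pi_j,\qquad\ell_j^0=\chi(F)-\beta(x_j-a_j).$$
Moreover $|\chi'-\beta|\le1/h\le\beta/2$ and $0\le\chi''=2\omega/h\le\beta^2/8$. If instead $\Omega(t)=t$, then $\chi'=\beta$ and $\chi''=0$.

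With $\bar y=\sum_j\pi_jy_j$, the Hessian of $\ell_j^0$ is the same for all $j$:
$$\mathcal H_x(y)=\beta\chi'(F)\operatorname{Var}_\pi(y)+\chi''(F)\,\bar y^2\le2\beta^2\sum_j\pi_jy_j^2.$$
Also,
$$\sum_j\pi_j(\partial_y\ell_j^0)^2=\beta^2\operatorname{Var}_\pi(y)+(\chi'-\beta)^2\bar y^2\le\beta^2\sum_j\pi_jy_j^2.$$
A shift $z$ with $\|z\|\le1/\beta$ changes $\pi_j$, $\chi'(F)$ and $\chi''(F)$ by bounded factors. It therefore changes $\operatorname{Var}_\pi(y)$ by a bounded factor, and $\bar y$ by at most $C\operatorname{Var}_\pi(y)^{1/2}$. Hence
$$\mathcal H_{x+z}(y)\le C\mathcal H_x(y).\tag{S.1}$$

*Part 2.* Both inequalities hold at $\tau=0$, where $\Psi^0=\omega(F)$. They are preserved by averaging over $Z$.

*Part 3.* Let $\Gamma=\sqrt\tau\,\Sigma^{1/2}$. Let $\mathbb E_x$ denote integration in $\gamma\in\mathbb R^p$ against the probability density proportional to $e^{-P}$, where $P(\gamma)=\ell_j^0(x+\Gamma\gamma)+|\gamma|^2/2$. With $f(\gamma)=\partial_y\ell_j^0(x+\Gamma\gamma)$,
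$$\partial_y\ell_j(x)=\mathbb E_xf,\qquad\partial_y^2\ell_j(x)=\mathbb E_x\mathcal H_{x+\Gamma\gamma}(y)-\operatorname{Var}_x(f).$$
Thus $(\partial_y\ell_j)^2\le\mathbb E_xf^2$ and $\partial_y^2\ell_j\le\mathbb E_x\mathcal H(y)$. Multiplying by $\psi_j$ and summing over $j$ gives the first two inequalities of part 3.

Let $\mathcal L=\Delta-\nabla P\cdot\nabla$. The functions $\mathcal Lw$ with $w\in C_c^\infty$ are dense among the mean zero square integrable functions (Cordero-Erausquin, Fradelizi and Maurey, 2004). Hence
$$\operatorname{Var}_x(f)=\sup_w\mathbb E_x\big[2\nabla f\cdot\nabla w-(\mathcal Lw)^2\big].$$
Bochner's identity reads $\mathbb E_x(\mathcal Lw)^2=\mathbb E_x[\|\nabla^2w\|_{HS}^2+\nabla w^\top\nabla^2P\,\nabla w]$. Completing the square, we obtain a form of the Helffer–Sjöstrand (1994) representation:
$$\partial_y^2\ell_j(x)=\inf_{w\in C_c^\infty}\mathbb E_x\big[\mathcal H_{x+\Gamma\gamma}(y-\Gamma\nabla w)+|\nabla w|^2+\|\nabla^2w\|_{HS}^2\big].\tag{S.2}$$
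So $\ell_j$ is convex. Therefore $\sum_j|\partial_y^2\psi_j|\le\mathcal I(y)+\mathcal K(y)$, which gives the last inequality of part 3.

*Part 4.* For $\|z\|\le1/\beta$, the density defining $\mathbb E_{x+z}$ is at most $e^6$ times the density defining $\mathbb E_x$. By (S.1) and (S.2), $\partial_y^2\ell_j(x+z)\le C\partial_y^2\ell_j(x)$. Next, $\partial_z^2\ell_j\le2\beta^2\|z\|^2$ everywhere. Cauchy–Schwarz for the form $\nabla^2\ell_j$, integrated along the segment from $x$ to $x+z$, gives
$$|\partial_y\ell_j(x+z)-\partial_y\ell_j(x)|^2\le C\beta^2\|z\|^2\,\partial_y^2\ell_j(x).$$
Since $\psi_j(x+z)\le e^3\psi_j(x)$, part 4 follows.

*Part 5.* Let $\Pi(v)=\mathbb P(\sqrt\tau Z\le v)$, with partial derivatives $\Pi_j$ and $\Pi_{jk}$. Let $\phi_\tau$ be the $N(0,\tau)$ density. For fixed $j$ write $y_k^\perp=y_k-\Sigma_{jk}y_j$. Conditioning on $Z_j$ and using part 1,
$$\Pi_j(v)=\phi_\tau(v_j)\,\mathbb P(\sqrt\tau Z_k^\perp\le v_k^\perp\ \text{for all }k\ne j),\qquad\psi_j(x)=\mathbb E\,\Pi_j(a-x-N).\tag{S.3}$$
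Hence $\psi_j\le\tau^{-1/2}$.

The function $\psi_j(x)\exp(|x|_\Sigma^2/2\tau)$ is a Laplace transform, so it is log-convex. Thus $\partial_y^2\ell_j\le|y|_\Sigma^2/\tau$. Minimizing the resulting quadratic upper bound on $\ell_j$ along the direction $y$ gives
$$(\partial_y\ell_j)^2\le\frac{2|y|_\Sigma^2}\tau(\ell_j-\inf\ell_j)\le\frac{2|y|_\Sigma^2}\tau\log\frac1{\sqrt\tau\,\psi_j}.$$
Now use $\log t\le2\sqrt t$. ∎

## S.2 Proof of Theorem 3.1

### S.2.1 The bounded case

**Proposition S.1.** *Let $S=\xi_1+\dots+\xi_n+Z_0$ be a sum of independent centered vectors, with $\|\xi_i\|\le\delta$ and $Z_0$ Gaussian. Suppose $\operatorname{Cov}(S)=\Sigma$ has unit diagonal. Then $d(M_a(S),M_a(Z))\le C\mathcal Q_a(\delta L)$.*

By Lemma 2.1(2) we may assume $\delta L\le1$. We may also assume that $Z_0=0$ and that $\Sigma$ is nonsingular. Indeed, let $\epsilon_0,\epsilon_1,\dots$ be independent vectors of independent signs, and consider
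$$\sqrt{1-1/k}\,\Big(\sum_i\xi_i+k^{-1/2}\sum_{l=1}^k\operatorname{Cov}(Z_0)^{1/2}\epsilon_l\Big)+k^{-1/2}\epsilon_0.$$
For large $k$ this sum satisfies the additional assumptions, and it converges in law to $S$. The bound passes to the limit because $M_a(Z)$ has a continuous distribution function. After this reduction,
$$\sum_i\mathbb E|\xi_i|_\Sigma^2=\mathbb E|S|_\Sigma^2=p.\tag{S.4}$$

Let $A\ge6$ and $A'\ge17$ be universal constants to be chosen. Set
$$\beta=\frac1{A\delta},\qquad\eta=\frac1{6\beta},\qquad h=A'\eta L,$$
$$\tau_0=\delta^2L,\qquad\tau_1=\max\{\tau_0,(ep)^{-12}\},\qquad\tau_2=1+\tau_0.$$
The constants below do not depend on $A$ until it is fixed in Lemma S.1, and do not depend on $A'$ until it is fixed in Section S.2.5.

Take $S$, $Z$ and $N$ independent. For $\tau\in[\tau_0,\tau_2]$ put
$$r=\sqrt{\tau_2-\tau},\qquad W=rS,\qquad W^{(i)}=r(S-\xi_i),\qquad H_\tau=M_a(W+\sqrt\tau Z+N).$$
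Then $\mathbb Eu_\tau(W)=\mathbb P(H_\tau>0)$, and $\mathbb E\Psi(W)$ is the density of $H_\tau$ at zero. Let $\Lambda$ be the supremum of the densities of $H_\tau$, over all points and all $\tau\in[\tau_0,\tau_2]$. It is at most $1/(4h)$. We shall prove that
$$|\mathbb Eu_\tau(W)-u_{\tau_2}(0)|\le C\eta(L\Lambda+1)\qquad\text{for }\tau_0\le\tau\le\tau_2.\tag{S.5}$$

### S.2.2 The change of variables

In this subsection and the next, $\tau\in[\tau_1,\tau_2]$. Fix $\varsigma\in\{-1,1\}$, let $\kappa=(ep)^{-10}$, and put $m_j=\log(1+\psi_j/\kappa)$. By Lemma 2.2, $0\le m_j\le17L$ and $\eta|\partial_zm_j|\le\|z\|/2$. The contraction principle and the implicit function theorem show that
$$x=b+\varsigma\eta\,m(b)$$
has a unique solution $b=b(x)$, smooth in $(\tau,x)$. It satisfies
$$\|b(x)-x\|\le17\eta L\le h,\qquad\Psi(b(x))\le e\,\Psi(x).\tag{S.6}$$

Define
$$V_\tau(x)=u_\tau(b)+\varsigma\eta\sum_j\{\psi_j(b)-\kappa m_j(b)\},\qquad b=b(x).$$
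Since $0\le\psi_j-\kappa m_j\le\psi_j$, Lemma 2.2(2) and (S.6) give $|V_\tau-u_\tau|\le C\eta L\Psi$. Hence
$$|\mathbb EV_\tau(W)-\mathbb Eu_\tau(W)|\le C\eta L\Lambda.\tag{S.7}$$
The identity $\mathrm d(\psi_j-\kappa m_j)=\psi_j\,\mathrm dm_j$ holds for variations of both $b$ and $\tau$. Therefore
$$\nabla V_\tau(x)=\nabla u_\tau(b),\qquad\partial_\tau V_\tau(x)=(\partial_\tau u_\tau)(b)=\tfrac12\operatorname{tr}\{\Sigma\nabla^2u_\tau(b)\}.\tag{S.8}$$

Write $\partial_yb=y+\zeta$. Differentiating the equation for $b$ gives
$$\zeta_k=-\varsigma\eta\,\frac{\partial_{y+\zeta}\psi_k(b)}{\psi_k(b)+\kappa},\qquad\|y+\zeta\|\le2\|y\|.$$
In particular $\sum_k\psi_k\zeta_k^2\le\eta^2\mathcal I_b(y+\zeta)$. By Lemma 2.2(3), $\mathcal I_b(\zeta)\le\mathcal I_b(y+\zeta)/36$ and $\mathcal K_b(\zeta)\le\mathcal I_b(y+\zeta)/18$. The triangle inequality for $\mathcal I_b^{1/2}$ then yields
$$\mathcal I_b(\zeta)\le\tfrac1{25}\mathcal I_b(y),\qquad\mathcal K_b(\zeta)\le\mathcal I_b(y).\tag{S.9}$$

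**Lemma S.1.** *If $A$ is large enough, then for $\tau_1\le\tau<\tau_2$,*
$$\varsigma\frac{\mathrm d}{\mathrm d\tau}\mathbb EV_\tau(W)\ge-\frac{C\delta}r\,\mathbb E\big|S^\top\nabla\Psi(b(W))\big|-\eta p^2\kappa^{1/2}\tau^{-5/4}.$$

*Proof.* For each $i$, write $y=\xi_i$, let $y'$ be an independent copy, and put $b_t=b(W^{(i)}+try)$ for $0\le t\le1$. Then $\dot b_t=r(y+\zeta_t)$ and $\|b_t-b_0\|\le2\delta\le1/\beta$. The point $b_0$ is independent of $(y,y')$. Set
$$I=\sum_i\mathbb E\,\mathcal I_{b_0}(y),\qquad K=\sum_i\mathbb E\,\mathcal K_{b_0}(y).$$
Lemma 2.2(4), applied in both directions, gives
$$c\mathcal K_{b_0}\le\mathcal K_{b_t}\le C\mathcal K_{b_0},\qquad c\mathcal I_{b_0}-CA^{-2}\mathcal K_{b_0}\le\mathcal I_{b_t}\le C\mathcal I_{b_0}+CA^{-2}\mathcal K_{b_0}.\tag{S.10}$$
Since $\mathbb Ey=0$, every smooth $f$ satisfies
$$\frac1r\,\mathbb E\big[S^\top\nabla f(b(W))\big]=\sum_i\mathbb E\int_0^1y^\top\nabla^2f(b_t)(y+\zeta_t)\,\mathrm dt.\tag{S.11}$$

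*The curvature.* Take $f=\Psi$. By (2.1), (S.9) and Cauchy–Schwarz,
$$-y^\top\nabla^2\Psi(b_t)(y+\zeta_t)\ge\tfrac12\mathcal K_{b_t}(y)-2\mathcal I_{b_t}(y).$$
By (S.10), the negative of (S.11) is thus at least $(c-CA^{-2})K-CI$. For large $A$ this gives
$$K\le CI+\frac Cr\,\mathbb E\big|S^\top\nabla\Psi(b(W))\big|.\tag{S.12}$$

*The derivative.* By (S.8) and (S.11) with $f=u_\tau$,
$$2\frac{\mathrm d}{\mathrm d\tau}\mathbb EV_\tau(W)=\sum_i\mathbb E\Big[\partial_{y'}^2u_\tau(b_1)-\int_0^1\partial_y^2u_\tau(b_t)\,\mathrm dt\Big]-\sum_i\mathbb E\int_0^1y^\top\nabla^2u_\tau(b_t)\zeta_t\,\mathrm dt.$$
The first sum vanishes if $b_1$ and $b_t$ are replaced by $b_0$. By Lemma 2.2(3) and (S.10), its absolute value is at most $C\delta(I+K)$.

For the second sum, evaluate everything at $b_t$ and use (S.9):
$$-\varsigma\,y^\top\nabla^2u_\tau\,\zeta=\eta\sum_k\frac{\partial_y\psi_k\,\partial_{y+\zeta}\psi_k}{\psi_k+\kappa}\ge\eta\Big\{\frac45\mathcal I(y)-\sum_k\frac{\kappa\,\psi_k(\partial_y\ell_k)^2}{\psi_k+\kappa}\Big\}.$$
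By Lemma 2.2(5), the last sum is at most $2p\kappa^{1/2}\tau^{-5/4}|y|_\Sigma^2$. Using (S.4), (S.10) and $\eta A^{-2}\le\delta$, we obtain
$$2\varsigma\frac{\mathrm d}{\mathrm d\tau}\mathbb EV_\tau(W)\ge c\eta I-C\delta(I+K)-2\eta p^2\kappa^{1/2}\tau^{-5/4}.$$
Insert (S.12). Since $\eta=A\delta/6$, the coefficient of $I$ is nonnegative for large $A$. We fix such an $A$. ∎

### S.2.3 The boundary term

**Lemma S.2.** *For $\tau_1\le\tau\le\tau_2$, $\ \mathbb E|S^\top\nabla\Psi(b(W))|\le C(L\Lambda+1)/\sqrt\tau$.*

*Proof.* Recall that $\sqrt\tau\ge(ep)^{-6}$ and $\tau\le2$. By Bernstein's inequality, outside an event of probability $(ep)^{-20}$,
$$\|S\|\le C\sqrt L,\qquad|S_j+S_k|\le C\sqrt{(1+\Sigma_{jk})L}+C\delta L\quad\text{for all }j,k.\tag{S.13}$$
Lemma 2.2(5) implies $|\partial_y\Psi|\le2p|y|_\Sigma/\tau$. By Cauchy–Schwarz and (S.4), the exceptional event contributes at most $2p^{3/2}(ep)^{-10}/\tau\le C/\sqrt\tau$. We now work on the event (S.13).

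Suppose first that $\sqrt\tau\le\eta L^{3/2}$. By Lemma 2.2(2),
$$|S^\top\nabla\Psi(b)|\le C\sqrt L\,\Psi(b)/h\le CL\Psi(b)/\sqrt\tau,$$
and $\mathbb E\Psi(b(W))\le e\Lambda$ by (S.6). This proves the claim in this case.

Now suppose $\sqrt\tau>\eta L^{3/2}$. Differentiating the first formula in (S.3) along the $j$-th column of $\Sigma$ gives $\sum_k\Sigma_{jk}\Pi_{jk}=-v_j\Pi_j/\tau$. Hence, for any $y$,
$$\sum_{j,k}y_j\Pi_{jk}=-\sum_j\frac{y_jv_j}\tau\Pi_j+\sum_{j<k}(y_j+y_k)(1-\Sigma_{jk})\Pi_{jk}.\tag{S.14}$$
Here $\Pi_j\ge0$, and $\Pi_{jk}\ge0$ for $j\ne k$. At $v=a-b-N$, the average of the left side over $N$ is $-\partial_y\Psi(b)$.

Let $J_1,J_2,J_3$ be the averages over $N$ of
$$\sum_j\frac{|v_j|}\tau\Pi_j,\qquad\sum_{j<k}(1-\Sigma_{jk})\Pi_{jk},\qquad\sum_{j<k}\sqrt{1+\Sigma_{jk}}\,(1-\Sigma_{jk})\Pi_{jk},$$
respectively. Taking $y=(1,\dots,1)$ in (S.14) shows that $2J_2\le\Psi(b)/h+J_1$. Taking $y=S$, and using $\delta L\le\min\{1,h\}$, we get
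$$|S^\top\nabla\Psi(b)|\le C\sqrt L\,(J_1+J_3)+C\Psi(b).$$
Splitting according to whether $|v_j|\le\sqrt{80L\tau}$, and using $\Pi_j\le\phi_\tau(v_j)$, gives
$$J_1\le C\sqrt{L/\tau}\,\Psi(b)+Cp(ep)^{-20}/\tau.$$
We claim that
$$J_3\le\frac{CL}\tau\,\mathbb P_{Z,N}\big(0<M_a(b+\sqrt\tau Z+N)\le\sqrt{\tau/L}\big)+\frac{Cp^2(ep)^{-20}}\tau.\tag{S.15}$$
At $b=b(W)$, (S.6) shows that the expectation of this probability is at most $\Lambda(\sqrt{\tau/L}+34\eta L)\le35\Lambda\sqrt{\tau/L}$. The lemma therefore follows from (S.15).

To prove (S.15), fix $N$ and scale so that $\tau=1$. Write $Z_l=\langle n_l,\gamma\rangle$, where $\gamma$ is standard Gaussian with density $\varphi$ and the $n_l$ are linearly independent unit vectors. Let $\mathcal P=\{z:\langle n_l,z\rangle\le v_l\text{ for all }l\}$. Let $R_{jk}\subset\mathcal P$ be the set where exactly the constraints $j$ and $k$ are tight, and let $\mu_{jk}$ be the integral of $\varphi$ over $R_{jk}$ with respect to $(p-2)$-dimensional measure. If $\theta_{jk}$ is the angle between $n_j$ and $n_k$, then $\Pi_{jk}=\mu_{jk}/\sin\theta_{jk}$. Thus
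$$\sqrt{1+\Sigma_{jk}}\,(1-\Sigma_{jk})\Pi_{jk}=\sqrt{1-\cos\theta_{jk}}\;\mu_{jk}\le\theta_{jk}\mu_{jk}.$$

All points of $R_{jk}$ have the same projection $z_{jk}$ onto the span of $n_j$ and $n_k$. If $|z_{jk}|>\sqrt{40L}$, then $\mu_{jk}\le(ep)^{-20}$.

For the other pairs, let $C_{jk}$ be the set of nonzero vectors of length at most $L^{-1/2}$ in the cone generated by $n_j$ and $n_k$. Its area is $\theta_{jk}/(2L)$. For $z\in R_{jk}$ and $w\in C_{jk}$,
$$\varphi(z+w)=\varphi(z)\,e^{-\langle z_{jk},w\rangle-|w|^2/2}\ge c\,\varphi(z).$$
So $R_{jk}+C_{jk}$ has Gaussian measure at least $c\,\theta_{jk}\mu_{jk}/L$. The point of $\mathcal P$ nearest to $z+w$ is $z$. These sets are therefore disjoint, and they lie in $\{0<\max_l(\langle n_l,\cdot\rangle-v_l)\le L^{-1/2}\}$. Summing over pairs proves (S.15). ∎

We now integrate Lemma S.1 from $\tau\ge\tau_1$ to $\tau_2$, once for each sign $\varsigma$. We have
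$$\int_0^{\tau_2}\frac{\mathrm d\tau}{r\sqrt\tau}=\pi,\qquad p^2\kappa^{1/2}\tau_1^{-1/4}\le1.$$
Together with Lemma S.2 and (S.7), this proves (S.5) for $\tau\ge\tau_1$.

### S.2.4 Very small times

**Lemma S.3.** *If $\tau_0\le\tau\le(ep)^{-12}$, then*
$$\Big|\frac{\mathrm d}{\mathrm d\tau}\mathbb Eu_\tau(W)\Big|\le C\delta^2(L^{3/2}\Lambda+1)\,\tau^{-3/2}+C\delta p^3\tau^{-3/4}.$$

The integral of this bound over $[\tau_0,(ep)^{-12}]$ is at most $C\delta(L\Lambda+1)$. So the lemma completes the proof of (S.5).

*Proof.* In this range $r^2\ge1/2$ and $\delta\le\sqrt\tau\le1$. Let $\partial_{(j)}$ be the derivative along the $j$-th column of $\Sigma$, and define
$$\mathcal S_j(f)=\mathbb E\big[\partial_{(j)}f(W)-r^{-1}S_jf(W)\big].$$
Then $2\frac{\mathrm d}{\mathrm d\tau}\mathbb Eu_\tau(W)=\sum_j\mathcal S_j(\psi_j)$. Fix $j$ and put $f_m=\partial_{(j)}^m\psi_j$.

*Product form.* Let $\mathsf G$ and $\mathsf g$ be the distribution function and density of $G_1/\beta$. By (S.3), $f_m$ is the average over $(G_j,T)$ of $\phi_\tau^{(m)}(x_j-s_j)R(x)$, where
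$$R(x)=\mathbb E_Z\prod_{k\ne j}\mathsf G(s_k-x_k^\perp-\sqrt\tau Z_k^\perp)$$
and the numbers $s_1,\dots,s_p$ depend only on $(G_j,T)$. Here we used $\partial_{(j)}R=0$.

Put $\vartheta_k^2=\operatorname{Var}(Z_k^\perp)>0$. Then $|y_k^\perp|\le\vartheta_k|y|_\Sigma$ and $|y_j|\le|y|_\Sigma$. With $\mathsf g_k=\mathsf g(s_k-x_k^\perp-\sqrt\tau Z_k^\perp)$,
$$|\partial_yR|\le|y|_\Sigma\sum_{k\ne j}\vartheta_k\,\mathbb E_Z\mathsf g_k,\qquad|\partial_z\partial_yR|\le\frac{|y|_\Sigma}{\sqrt\tau}\sum_{k\ne j}\vartheta_k\,\mathbb E_Z\big[|z^\top\Sigma^{-1}Z|\,\mathsf g_k\big].\tag{S.16}$$
The second bound comes from Gaussian integration by parts in the direction $z$. Note that $\mathbb E|z^\top\Sigma^{-1}Z|\le|z|_\Sigma$.

*Concentration.* The pair $(W_j,W_k^\perp)$ has covariance matrix $r^2\operatorname{diag}(1,\vartheta_k^2)$, and its summands are bounded by $2\delta$. A centered variable with $|Y|\le1$ satisfies $|\mathbb Ee^{\mathrm iY}|\le e^{-\mathbb EY^2/3}$. So the characteristic function of the pair is at most $\exp\{-c(t_1^2+\vartheta_k^2t_2^2)\}$ in modulus on $[-c/\delta,c/\delta]^2$.

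Esseen's (1966) inequality bounds the probability of a square of side $\delta$ by $C\delta^2$ times the integral of that modulus over this region. The probability is therefore at most $C\delta^2/\vartheta_k$. Likewise $\mathcal Q(W_j;\delta)\le C\delta$. Both bounds also hold for $W^{(i)}$, since $\|W-W^{(i)}\|\le\delta$.

The functions $\phi_\tau$ and $\mathsf g$ vary on scales at least $\delta$. Summing over a grid of mesh $\delta$ gives, for all $s,s'$ and $m\le3$,
$$\mathbb E\big[|\phi_\tau^{(m)}(W_j^{(i)}-s)|\,\mathsf g(s'-(W^{(i)})_k^\perp)\big]\le\frac{C\tau^{-m/2}}{\vartheta_k}.$$
In the same way, $\mathbb E\phi_{4\tau}(W_j^{(i)}-s)\le C$ and $\mathbb E\phi_\tau'(W_j-s)^2\le C\tau^{-3/2}$.

Combining this with (S.16), we get for fixed $w,y,z$ and $m\le2$,
$$\begin{aligned}\mathbb E\big|(\partial_yf_m-y_jf_{m+1})(W^{(i)}+w)\big|&\le Cp\,\tau^{-m/2}|y|_\Sigma,\\ \mathbb E\big|(\partial_z\partial_yf_m-y_jz_jf_{m+2})(W^{(i)}+w)\big|&\le Cp\,\tau^{-(m+1)/2}|y|_\Sigma|z|_\Sigma.\end{aligned}\tag{S.17}$$

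Let $\Theta_j$ be the supremum of $\mathbb E|f_3(W^{(i)}+w)|$ over $i$ and $\|w\|\le\delta$. We have $|\phi_\tau'''|\le C\tau^{-3/2}(L^{3/2}\phi_\tau+p^{-1}\phi_{4\tau})$. Also $\psi_j(W^{(i)}+w)\le e^3\psi_j(W)$, by Lemma 2.2(2). Hence
$$\Theta_j\le C\tau^{-3/2}\{L^{3/2}\mathbb E\psi_j(W)+1/p\}.\tag{S.18}$$

*Two applications of Stein's identity.* For each $i$ let $y=\xi_i$, and let $y',y''$ be independent copies. Taylor expansion around $W^{(i)}$ gives
$$\mathcal S_j(f)=r\sum_i\mathbb E\int_0^1\big[y_j'\,\partial_{y'}\partial_yf-(1-t)\,y_j\,\partial_y^2f\big](W^{(i)}+try)\,\mathrm dt.$$
Put $\lambda_{i,t}=y_j'^2y_j-(1-t)y_j^3$, so that $\sum_i\mathbb E|\lambda_{i,t}|\le2\delta$. By (S.17) and (S.4), for $m=0,1$,
$$\Big|\mathcal S_j(f_m)-r\sum_i\mathbb E\int_0^1\lambda_{i,t}\,f_{m+2}(W^{(i)}+try)\,\mathrm dt\Big|\le C\delta p^2\tau^{-(m+1)/2}.\tag{S.19}$$
The case $m=1$ gives $|\mathcal S_j(f_1)|\le2\delta\Theta_j+C\delta p^2/\tau$. By Cauchy–Schwarz, $|\mathbb E[S_jf_1(W)]|\le C\tau^{-3/4}$. Since $\partial_{(j)}f_1=f_2$, it follows that
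$$|\mathbb Ef_2(W)|\le C\big(\delta\Theta_j+\delta p^2/\tau+\tau^{-3/4}\big).$$

In the case $m=0$ of (S.19), replace the argument $W^{(i)}+try$ by $W^{(i)}+ry''$. The new argument has the law of $W$ and is independent of $\lambda_{i,t}$. We have $|\lambda_{i,t}|\le\delta^2(|y_j|+|y_j'|)$, so Cauchy–Schwarz and (S.4) give
$$\sum_i\mathbb E\big[|\lambda_{i,t}|\,(|y|_\Sigma+|y''|_\Sigma)\big]\le4\delta^2\sqrt p.$$
By the first line of (S.17), the replacement costs at most $C\delta^2(\Theta_j+p^{3/2}/\tau)$. Using $\delta\le\sqrt\tau\le1$, we conclude that
$$|\mathcal S_j(\psi_j)|\le C\delta^2\Theta_j+C\delta p^2\tau^{-3/4}.$$
Sum over $j$, using (S.18) and $\mathbb E\Psi(W)\le\Lambda$. ∎

### S.2.5 Completion of the proof of Proposition S.1

Let $D=\sup_\tau d(H_\tau,H_{\tau_2})$. Adding a constant to all coordinates of $a$ does not change $\Lambda$. So (S.5) gives $D\le C_1\eta(L\Lambda+1)$, with $C_1$ independent of $A'$.

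The logarithm of the density of $H_\tau$ is $1/h$-Lipschitz, by Lemma 2.2(2). Hence
$$\Lambda\le\frac eh\sup_\tau\mathcal Q(H_\tau;h)\le\frac eh\{\mathcal Q(H_{\tau_2};h)+2D\}.$$
Take $A'=\max\{17,4eC_1\}$. The two inequalities then give $D\le\mathcal Q(H_{\tau_2};h)+2C_1\eta$.

Let $\Xi=\sqrt{\tau_0}Z'+N$, with $Z'$ an independent copy of $Z$. Then $\mathbb E\|\Xi\|\le Ch$, and $H_{\tau_0}$ and $H_{\tau_2}$ have the laws of $M_a(S+\Xi)$ and $M_a(Z+\Xi)$. Lemma 2.1 gives, in turn,
$$d(H_{\tau_2},M_a(Z))\le C\mathcal Q_a(h),\qquad D\le C\mathcal Q_a(h),$$
$$d(M_a(S),H_{\tau_0})\le C\mathcal Q(H_{\tau_0};h)\le C\mathcal Q_a(h).$$
Since $h\le C\delta L$, the triangle inequality proves the proposition. ∎

### S.2.6 Truncation

Write $S=U_{n,k}=\sum_{i\le k}\xi_i+Z_0$, with $\xi_i=X_i/\sqrt n$. Put $\delta=B/\sqrt n$ and $\mathsf m=\sum_{i\le k}\mathbb E[\|\xi_i\|^2\mathbb 1\{\|\xi_i\|>\delta\}]$. Then $\delta L+\mathsf m/\delta\le\varepsilon_n$.

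Realize $\xi_i$ as $(1-I_i)\xi_i^-+I_i\xi_i^+$, with all variables independent. Here $I_i$ is Bernoulli with mean $\mathbb P(\|\xi_i\|>\delta)$, and $\xi_i^-$, $\xi_i^+$ have the laws of $\xi_i$ given $\|\xi_i\|\le\delta$ and given $\|\xi_i\|>\delta$. If a conditioning event is null, take the corresponding variable to be zero. Define
$$S^-=\sum_i\xi_i^-+Z_0,\qquad S^\circ=\sum_i(1-I_i)\xi_i^-+Z_0.$$
Then $\|\mathbb ES^\circ\|\le\mathsf m/\delta$. The matrix $\Sigma-\operatorname{Cov}(S^\circ)$ is positive semidefinite, with diagonal entries at most $2\mathsf m$. Let $Z_1$ be an independent centered Gaussian vector with this covariance, so that $\mathbb E\|Z_1\|\le C\sqrt{\mathsf mL}\le C\varepsilon_n$.

Proposition S.1 applies to $S^*=S^\circ-\mathbb ES^\circ+Z_1$, with $2\delta$ in place of $\delta$. It gives $d(M_a(S^*),M_a(Z))\le C\mathcal Q_a(\varepsilon_n)$.

Both $\|S-S^-\|$ and $\|S^*-S^-\|$ are bounded by
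$$R=\sum_iI_i(\delta+\|\xi_i^+\|)+\mathsf m/\delta+\|Z_1\|.$$
This variable is independent of $S^-$, and $\mathbb ER\le C\varepsilon_n$. By Lemma 2.1(1),
$$d(M_a(S),M_a(S^*))\le C\mathcal Q(M_a(S^-);\varepsilon_n)\le C\mathcal Q(M_a(S^*);\varepsilon_n)\le C\mathcal Q_a(\varepsilon_n).$$
This proves Theorem 3.1. ∎

## S.3 Proof of Theorem 3.2

Repeat Section S.2.2 with $\Omega(t)=t$, $\delta=B/\sqrt n$, $\tau\in[0,1]$ and $r=\sqrt{1-\tau}$. Take $m_j=\log\psi_j$ and $V_\tau(x)=u_\tau(b(x))$.

Now $\Psi\equiv1$, so $\sum_j\psi_j\,\mathrm dm_j=0$ and (S.8) holds. The formula for $\zeta$, the bounds (S.9) and the proof of Lemma S.1 remain valid with $\kappa=0$, and they then use only parts 2–4 of Lemma 2.2. Since $\nabla\Psi=0$, we obtain
$$\varsigma\,\frac{\mathrm d}{\mathrm d\tau}\mathbb EV_\tau(W)\ge0.$$

It remains to compare $V_\tau$ with $u_\tau$. If $\varsigma=1$, then $x\le b$. Monotonicity and convexity of $u_\tau$ give
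$$0\le u_\tau(b)-u_\tau(x)\le-\eta\sum_j\psi_j(b)\log\psi_j(b)\le\eta\log p.$$
If $\varsigma=-1$, then $x\ge b$. Jensen's inequality gives
$$0\le u_\tau(x)-u_\tau(b)\le\beta^{-1}\log\sum_j\psi_j(b)^{1-\beta\eta}\le\eta\log p.$$
Hence $|\mathbb EF(S_n)-\mathbb EF(Z)|\le2\eta\log p$. Finally, $0\le F-M_a\le\beta^{-1}\log p$. ∎

## S.4 Proofs of Corollaries 3.2 and 4.1

**Corollary 3.2.** We cap the coordinates, as CCKK do. Since $K\ge c$ and $g\ge c$, we may assume that $KL/\sqrt n$ is small.

Let $\bar X_{ij}$ be the projection of $X_{ij}$ onto $[-B,B]$, where $B=3K\log(en)$. Then
$$\mathbb P(|X_{ij}-\bar X_{ij}|>t)\le2(en)^{-3}e^{-t/K}.$$
Therefore $\mathbb Ee^{|X_{ij}-\bar X_{ij}|/2K}\le1+2(en)^{-3}$ and $\mathbb E(X_{ij}-\bar X_{ij})^2\le4K^2(en)^{-3}$.

Let $\bar S$ be the centered scaled average of the $\bar X_i$, and let $(Z,\bar Z)$ be Gaussian with the covariance of $(S_n,\bar S)$. Chernoff and union bounds show that $\|S_n-\bar S\|$ and $\|Z-\bar Z\|$ are each at most $t=CK\log(epn)/\sqrt n$, with probability at least $1-C/n$.

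The coordinates of $\bar Z$ have variances in $[1/2,2]$, and $\mathbb E\|\bar Z\|\le Cg$. After standardization, apply Corollary 3.1 to $\bar S$ and Lemma 2.1(2) to $(\bar Z,-\bar Z)$. This gives $\rho(S_n)\le Cg(BL/\sqrt n+t)+C/n$, which is the claim. ∎

**Corollary 4.1.** Let $k=\lfloor1/\alpha\rfloor$, and concatenate $k$ independent copies of each $X_i$. The bound $B$ is unchanged and $\log(ekp)\le L+\log(1/\alpha)$. By Gaussian concentration, the new width is at most $g+\sqrt{2\log k}$. With $\alpha'=\mathbb P(S_n\notin A)$, Corollary 3.1 applied to $A^k$ gives
$$|(1-\alpha')^k-(1-\alpha)^k|\le C\gamma_n.$$
If $\alpha>1/2$, then $k=1$ and we are done. Otherwise $(1-\alpha)^k\ge1/4$, so both powers lie in $[1/8,1]$ when $\gamma_n\le c$. On that interval the $k$-th root has derivative at most $8/k\le16\alpha$. Hence $|\alpha'-\alpha|\le C\alpha\gamma_n$. ∎
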